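\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\La}{\Lambda}
\newcommand{\fuk}{\mathcal{F}uk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cobto}{\leadsto}

\begin{document}

\title[Cobordism without monotonicity]{Lagrangian cobordism and cone decompositions without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
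\maketitle
\tableofcontents

\section{Introduction}

This paper shows that, in an arbitrary closed symplectic manifold, an object of the derived Fukaya category is an iterated cone on $L_1,\dots,L_k$ exactly when it is isomorphic to the positive end of an unobstructed cobordism with these negative ends. It also shows that monotone embedded cobordisms do not suffice to produce all exact triangles.

A Lagrangian cobordism $V:L\cobto(L_1,\dots,L_k)$ is a Lagrangian in $\C\times M$ with one positive end modelled on $L$ and $k$ negative ends modelled on the $L_i$. Biran and Cornea~\cite{BC1,BC2} proved that $V$ presents $L$ as an iterated cone on the $L_i$, functorially with respect to concatenation. They work over $\Z_2$. They assume that $V$ is embedded and monotone, and that $\pi_1(V)$ has trivial (in some cases, torsion) image in $\pi_1(M)$.

Their theorem has since been carried over to other situations in which holomorphic disks are absent or tightly controlled. These include curves on surfaces~\cite{Ha,RF}, cobordisms bounding no holomorphic disks~\cite{SS,BCS}, exact cobordisms in Liouville manifolds~\cite{Bo}, and exact immersed marked cobordisms~\cite{BC3}, for which a converse is also known. In general the disks have to be compensated by bounding cochains~\cite{FOOO,AJ}. In that setting the theorem has remained a prediction (see the introduction of~\cite{Hi}). The closest results we know are those of Hicks~\cite{Hi}, who compares the Floer algebras of the two ends of cylindrical and of mutation cobordisms, and of Hirschi and Hugtenburg~\cite{HH}, who compare open Gromov--Witten invariants.

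We use the Fukaya category in the form given to it by Fukaya~\cite{Fu}. A \emph{brane} is a closed, immersed, oriented, relatively spin Lagrangian with a weak bounding cochain. The branes with potential $\lambda$, supported on a fixed but arbitrary finite clean collection of Lagrangians, form an $A_\infty$-category $\fuk^\lambda(M)$ over the Novikov field.

This theory concerns closed Lagrangians, so we close cobordisms up. We regard $V$ as part of a closed Lagrangian $\widehat V\subset\Sigma\times M$, where $\Sigma$ is a suitable closed surface. The basic example is the double of $V$. We call $V$ \emph{unobstructed} if $\widehat V$ is given a weak bounding cochain. Every such cochain induces brane structures on the ends of $V$. The precise formulation is Definition~\ref{d:unob}.

\begin{mainthm}\label{t:A}
Let $M$ be any closed symplectic manifold, and let $L_1,\dots,L_k$ be branes with potential $\lambda$.
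\begin{itemize}
\item[i.] An unobstructed cobordism $V:L\cobto(L_1,\dots,L_k)$, possibly immersed, determines exact triangles in $D\fuk^\lambda(M)$,
$$Z_{i-1}\to Z_i\to L_i\to Z_{i-1}[1],\qquad 1\le i\le k,$$
with $Z_0=0$, and an isomorphism $L\cong Z_k$.
\item[ii.] Conversely, every object of $D\fuk^\lambda(M)$ that has such a decomposition is isomorphic to a brane $L$ for which there is an unobstructed cobordism $L\cobto(L_1,\dots,L_k)$.
\end{itemize}
\end{mainthm}

Write $\widetilde{\mathcal F}(V)$ for the decomposition in part i. It behaves under concatenation as in the monotone case.

\begin{mainthm}\label{t:B}
Suppose that an unobstructed cobordism $V$ is the concatenation of $V''$ and $V'$, the positive end of $V'$ being attached to a negative end of $V''$. Then $V'$ and $V''$ are unobstructed. Moreover, $\widetilde{\mathcal F}(V)$ is the refinement of $\widetilde{\mathcal F}(V'')$ by $\widetilde{\mathcal F}(V')$, up to rescaling the ends by nonzero scalars.
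\end{mainthm}

Our third result concerns the original setting of~\cite{BC2}. There Biran and Cornea define a surjection
$$\Theta:G_{cob}(M)\to K_0(D\fuk(M))$$
from the monotone cobordism group, and ask when it is an isomorphism. Versions of $\Theta$ are isomorphisms in the situations of~\cite{Ha,RF,BC3}. The original one fails to be so for the projective plane.

\begin{mainthm}\label{t:C}
Let $\T\subset\C P^2$ be the Clifford torus, and adopt the conventions of~\cite{BC2}. Every connected monotone cobordism having $\T$ as an end is diffeomorphic to $\T\times[0,1]$. The class of $\T$ is nonzero in $G_{cob}(\C P^2)$ and zero in $K_0(D\fuk(\C P^2))$. Thus $\Theta$ is not injective. The functor of~\cite{BC2} is not full.
\end{mainthm}

\subsubsection*{Organization of the paper}
In \S\ref{s:prereq} we state what is needed from~\cite{Fu}. Unobstructed cobordisms are defined in \S\ref{s:closure}. Theorems~\ref{t:A} and~\ref{t:B} and their corollaries are proved in \S\ref{s:proof}. Theorem~\ref{t:C} is proved in \S\ref{s:cp2}, which is independent of the rest and uses no virtual techniques. The appendix contains two algebraic lemmas.

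\subsection{Context and consequences of Theorem~\ref{t:A}}

The next statement does not mention closures. In it, $J$ is the almost complex structure used to define the Fukaya category of $M$.

\begin{cor}\label{c:criteria}
Let $V:L\cobto(L_1,\dots,L_k)$ be a connected, embedded, oriented, relatively spin cobordism with connected cylindrical ends. In each of the following cases $V$ is unobstructed, so that $L$ is an iterated cone on $L_1,\dots,L_k$.
\begin{itemize}
\item[i.] All nonconstant $(i\oplus J)$-holomorphic disks on $V$ have positive Maslov index, and all nonconstant $J$-holomorphic spheres have positive Chern number. The ends then carry the zero cochain.
\item[ii.] The Maslov index vanishes on $\pi_2(\C\times M,V)$, and
$$H^2(V,\partial V;\R)=H^2(V,S;\R)=0$$
for a union $S$ of ends that carry degree one bounding cochains with potential $0$. The cochains on $S$ can be prescribed arbitrarily, and the other ends acquire bounding cochains.
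\end{itemize}
\end{cor}

Case i contains the characteristic zero form of the decomposition theorem of~\cite{BC2}, with no condition on $\pi_1$. Case ii allows disks of Maslov index zero on $V$ and on its ends. If $\dim M=6$ and $S=\partial V$, its cohomological hypothesis reads $b_2(V)=0$.

\begin{rem}
Theorems~\ref{t:A} and~\ref{t:B} have the following limits.

a. The ground field is $\R$, as in~\cite{Fu}. Non-orientable cobordisms are therefore not covered.

b. Bounding cochains on the noncompact manifold $V$ itself appear in~\cite{Hi,HH}, in other models of Floer theory. We expect such a cochain to extend to the double, but we neither prove nor use this.

c. Theorem~\ref{t:B} is the composition law for $\widetilde{\mathcal F}$. We do not prove that bounding cochains on two pieces can always be glued. Nor do we study how $\widetilde{\mathcal F}(V)$ changes with the closure or under isotopy. In these respects we obtain less than the functor of~\cite{BC2}.
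\end{rem}

\subsection{The Grothendieck group}

Let $G^\lambda_{cob}(M)$ be the abelian group generated by the branes with potential $\lambda$, with one relation $L=L_1+\dots+L_k$ for each unobstructed cobordism. The following should be compared with Theorem~\ref{t:C}, in whose setting Lagrangians with vanishing Floer homology are excluded from the start.

\begin{cor}\label{c:K}
The map $L\mapsto[L]$ induces a surjection $G^\lambda_{cob}(M)\to K_0(D\fuk^\lambda(M))$. Its kernel is generated by the branes with vanishing Floer cohomology.
\end{cor}

\subsection{Outline of the proofs}

Surround the interesting part of $V$ by a polygon $P\subset\C$, each side of which crosses one end. The surface $\Sigma$ is chosen so that the sides extend to closed curves $\gamma_0,\dots,\gamma_k$ that bound a second polygon of the same area. A count of these two polygons shows that $\gamma_0$ is an iterated cone on $\gamma_1,\dots,\gamma_k$. We then regard $\widehat V$ as a Lagrangian correspondence from the surface to $M$. Its functor sends $\gamma_i$ to the $i$-th end and preserves exact triangles.

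The functor, and the way in which it induces bounding cochains, are due to Fukaya~\cite{Fu}. The relation among the $\gamma_i$ is an iterated form of Seidel's triangle~\cite{Se}, and an analogue for closed curves of the polygon relation in~\cite{HKK}. We prove it directly in the model at hand. Bosshard~\cite{Bo} transported such a universal decomposition from a disk with stops in the exact case. The cobordisms in Theorem~\ref{t:A}.ii are variants of the traces of zero-size surgery in~\cite{BC3}.

For Theorem~\ref{t:C} we refine Chekanov's cobordism invariance of the number of Maslov two disks~\cite{Ch}. As Damian~\cite{Da} did for closed Lagrangians, we record the boundaries of the disks in the fundamental group. This gives a central element of $\Z_2[\pi_1(V)]$, which severely restricts the $3$-manifold $V$. Other obstructions to three-ended monotone cobordisms were found in~\cite[Theorem 2.2.3]{BC1} and~\cite{Og}.

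\section{Prerequisites}\label{s:prereq}

\subsection{Branes}

Let $\La_0$ be the ring of series $\sum a_jT^{E_j}$ with $a_j\in\R$ and $0\le E_j\to\infty$. Let $\La_+$ be its maximal ideal and $\La$ its fraction field. All structures over $\La_0$ are $\Z_2$-graded, complete and \emph{gapped}, meaning that their exponents lie in a discrete submonoid of $\R_{\ge0}$. \emph{Reduction} means reduction modulo $\La_+$. We assume $M$ connected and fix a background class for relative spin structures.

A \emph{clean collection} $\mathbb L$ is a finite set of closed, oriented, relatively spin, immersed Lagrangians all of whose fibre products $K\times_MK'$ are clean. We assume that $\mathbb L$ is closed under changes of orientation and of relative spin structure. Let $CF(K,K')$ be the completed de Rham complex of $K\times_MK'$ over $\La_0$, twisted by the usual orientation local system. By~\cite[\S3]{Fu}, these complexes form a strictly unital, gapped, curved $A_\infty$-category with operations
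$$\m_r:CF(K_0,K_1)\otimes\dots\otimes CF(K_{r-1},K_r)\to CF(K_0,K_r).$$
We list the sides $K_0,\dots,K_r$ of a holomorphic polygon counterclockwise. The opposite convention, used in~\cite{BC2}, reverses the numbering of the ends of a cobordism.

We adjoin finite direct sums and shifts. Geometrically, these are disjoint unions and reversals of orientation. For $\lambda\in\La_+$, a \emph{brane with potential $\lambda$} is such a sum $K$ together with an odd element $b\in CF(K,K)$ of zero reduction satisfying
$$\sum_{r\ge0}\m_r(b,\dots,b)=\lambda e_K,$$
where $e_K$ is the unit. We call $b$ a bounding cochain. Inserting the cochains in the operations and extending scalars to $\La$ gives $\fuk^\lambda(M)$. Its triangulated envelope, without idempotent completion, is $D\fuk^\lambda(M)$. The ends of all cobordisms in \S\S\ref{s:closure}--\ref{s:proof}, and in Corollary~\ref{c:criteria}, are assumed to be sums of members of $\mathbb L$.

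\subsection{The correspondence tri-module}

Let $\Sigma$ be a closed connected surface of positive genus, with an area form and a compatible complex structure. Let $\overline\Sigma$ be the surface with the opposite structures. Fix a clean collection $\mathbb G$ of essential simple closed curves in $\overline\Sigma$, and a clean collection $\mathbb X$ in $\Sigma\times M$. Assume that each $X\in\mathbb X$ meets $\gamma\times N$ cleanly for all $\gamma\in\mathbb G$ and $N\in\mathbb L$. Let $D(X;\gamma,N)$ be the completed, twisted de Rham complex of this intersection. We use the following facts.

\begin{itemize}
\item[(F1)] \cite[\S5]{Fu} The complexes $D(X;\gamma,N)$ form a unital gapped $A_\infty$ tri-module. The curved categories of $\overline\Sigma$ and $\Sigma\times M$ act on the left, and that of $M$ acts on the right.
\item[(F2)] \cite[\S\S3, 5]{Fu} The operations come from moduli spaces of stable holomorphic polygons and quilts. After folding, a quilt is a strip in $\Sigma\times M$, holomorphic for the product structure, with one side on the $X$'s and the other on the products $\gamma\times N$. The coefficient of $T^E$ in an operation vanishes unless there is a stable curve of area $E$ with the given corners. Its effect on the degrees of forms is given by the index formula. Up to any prescribed area and number of inputs, the operations can be taken to be virtual pull-push maps.
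\item[(F3)] \cite[\S8.1]{FOOO} Changing a relative spin structure by $\xi\in H^1(\,\cdot\,;\Z_2)$ twists the orientation local systems by $\xi$. It changes the sign of a polygon by the holonomy of $\xi$ along its boundary.
\end{itemize}

Different auxiliary choices give equivalent structures~\cite[\S14]{Fu}. We fix one model for the category of $M$ and always regard $D$ as a module over it.

By unitality we may replace $\m_0$ by $\m_0-\lambda e$ in the categories of both $\Sigma\times M$ and $M$. Then $D$ is still a tri-module, because the two new terms in its relations cancel. With this change understood, branes with potential $\lambda$ are ordinary solutions of the Maurer--Cartan equation. The curves in $\mathbb G$ bound no disks, and we give them the zero cochain.

Let $\widehat{\mathcal F}$ be the opposite of the category of unital right $\fuk^\lambda(M)$-modules. The Yoneda functor $\mathcal Y(L)=CF(L,-)$ embeds $D\fuk^\lambda(M)$ in $H^0\widehat{\mathcal F}$ as a full triangulated subcategory. For a brane $X$ with potential $\lambda$ and a curve $\gamma$, (F1) gives unital $A_\infty$-functors
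\begin{align*}
\Phi_X&:\fuk^0(\overline\Sigma)\to\widehat{\mathcal F},&\gamma&\mapsto D(X;\gamma,-),\\
\Psi_\gamma&:\fuk^\lambda(\Sigma\times M)\to\widehat{\mathcal F},&X&\mapsto D(X;\gamma,-).
\end{align*}
They extend to twisted complexes and preserve exact triangles. We write a dot for the action of a single morphism on $D$.

\subsection{Slices}

We say that $X$ \emph{has slice $K$ over $\gamma$} if $X$ is transverse to $\gamma\times M$ and meets it in $\{p\}\times K$ for a single point $p$. Along the slice we have $TK\subset TX$. Since $X$ is Lagrangian, it follows that
\begin{equation}\label{e:split}
TX=\ell\oplus TK,
\end{equation}
where $\ell\subset T_p\Sigma$ is a line transverse to $\gamma$, which may vary along $K$. In particular $X$ meets $\gamma\times N$ cleanly, along $K\times_MN$.

We give $K$ the orientation and relative spin structure for which the local system defining $D(X;\gamma,K)$ is even and trivial along the diagonal $K\subset K\times_MK$. These exist by (F3); compare~\cite[\S6]{Fu}. The symbol $\one\in D(X;\gamma,K)$ denotes any function that is locally $\pm1$ on the diagonal and zero elsewhere.

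In the same way, for $\delta\in\mathbb G$ we give $\delta\times K$ the orientation and relative spin structure that provide an even element $\one_\delta\in D(\delta\times K;\delta,K)$, equal to $1$ on the diagonal copy of $\delta\times K$. All these notions extend to direct sums, one summand at a time.

\begin{lem}\label{l:const}
The following hold on the cohomology of the reductions, up to locally constant signs.
\begin{itemize}
\item[i.] If $X$ has slice $K$ over $\gamma$, then $y\mapsto\one\cdot y$ is an isomorphism $CF(K,N)\to D(X;\gamma,N)$ for every $N$. If $X$ is embedded, then $x\mapsto x\cdot\one$ is the restriction $H^*(X)\to H^*(K)$.
\item[ii.] If $X=\delta\times K$, then $x\mapsto x\cdot\one_\delta$ is an isomorphism $CF(X,X)\to D(X;\delta,K)$. If $\gamma$ meets $\delta$ transversely in one point $p$, and $p\in CF(\gamma,\delta)$ is even, then $X$ has slice $K$ over $\gamma$ and $p\cdot\one_\delta=\one$.
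\item[iii.] Suppose in addition that $\delta'$ meets $\gamma$ and $\delta$ only at $p$. Suppose that the angles in $\Sigma$ from $\gamma$ to $\delta$ and to $\delta'$ satisfy $0<\theta<\theta'<\pi$. Then, for $X'=\delta'\times K'$, the map $x\mapsto x\cdot\one$ is an isomorphism $CF(X',X)\to D(X';\gamma,K)$.
\end{itemize}
\end{lem}

\begin{proof}
Each map is defined by constant triangles with one corner on a diagonal. A stable constant triangle has no nodes, so these triangles form a closed manifold. In the three cases where an isomorphism is asserted, evaluation identifies this manifold both with the manifold underlying the source and with that underlying the target. In the other two cases it is $K$. It maps identically onto the diagonal at the output, and by inclusion into $X$ at the relevant input. It therefore suffices to show that the triangles are regular. The orientation of the moduli space then also identifies the local systems involved.

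By~\eqref{e:split}, the linearized operator is the sum of an operator on $T\Sigma$ and an operator on $TM$. On $TM$ two of the three boundary conditions agree. The operator is then that of a constant strip at a clean intersection, so it is onto, with constant kernel.

The same holds on $T\Sigma$, except in case iii. There the boundary conditions are the tangent lines of $\delta',\delta,\gamma$, in this order. They are parallel to the sides of a Euclidean triangle, listed counterclockwise. The index is thus zero, and a Cauchy--Riemann operator of index zero on a line bundle over a disk is invertible.
\end{proof}

\begin{dfn}
A brane $(X,b)$ \emph{restricts to} a brane $(K,b_K)$ over $\gamma$ if $X$ has slice $K$ and there is an even cocycle $u\in D((X,b);\gamma,(K,b_K))$ whose reduction is cohomologous to $\one$.
\end{dfn}

This is how bounding cochains are transported by correspondences in~\cite[\S\S6--7]{Fu}, where the next statement is proved for $\lambda=0$.

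\begin{prop}\label{p:restrict}
Let $(X,b)$ be a brane with potential $\lambda$ and with slice $K$ over $\gamma$. Then $(X,b)$ restricts to some brane $(K,b_K)$ with potential $\lambda$. For any such restriction, $u$ induces an isomorphism $\Phi_{(X,b)}(\gamma)\cong\mathcal Y(K,b_K)$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:const}.i, we may apply Lemma~\ref{l:obstr} to the right $CF(K,K)$-module $D((X,b);\gamma,K)$ and the element $\one$. This produces $b_K$ and $u$. The second assertion follows from Lemmas~\ref{l:const}.i and~\ref{l:yoneda}.
\end{proof}

\subsection{Cone decompositions}

Following~\cite[\S2.6]{BC2}, we call data as in Theorem~\ref{t:A}.i a \emph{cone decomposition} of $L$ with \emph{linearization} $(L_1,\dots,L_k)$. Two of them agree \emph{up to rescaling} if there are isomorphisms $Z_i\to Z_i'$, compatible with the maps from $L$, which together with nonzero multiples of $\mathrm{id}_{L_i}$ form isomorphisms of triangles. To \emph{refine} a decomposition is to substitute in it a cone decomposition of one of the $L_i$. Exact functors preserve these notions.

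\section{Unobstructed cobordisms}\label{s:closure}

\subsection{A pair of polygons}

Let $k\ge1$. A \emph{polygon} is a compact disk $P\subset\C$ with $k+1$ corners, whose angles lie in $(0,\pi)$ and whose sides $s_0,\dots,s_k$ are smooth, and straight near the corners. The sides are numbered counterclockwise, with indices modulo $k+1$.

Take a second copy $P^*$ of $P$ and identify corresponding corners, so that near each corner the two copies form opposite sectors of a plane. Call the result $\widetilde P$. The sides join up to smooth closed curves $\gamma_i=s_i\cup s_i^*$. We orient $\gamma_1,\dots,\gamma_k$ along $\partial P$ and $\gamma_0$ against it. Thus
\begin{equation}\label{e:homol}
\gamma_1+\dots+\gamma_k-\gamma_0=\partial P-\partial P^*.
\end{equation}
We consider surfaces $\Sigma$ that contain $\widetilde P$ symplectically and $\pi_1$-injectively.

\begin{lem}\label{l:confine}
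Let $\Gamma\subset\Sigma$ be a compact, connected, $\pi_1$-injective subpolyhedron. A nonconstant holomorphic disk with boundary in $\Gamma$, continuous up to the boundary, lies in the closure of one component of the interior of $\Gamma$.
\end{lem}

\begin{proof}
Lift the disk to the universal cover, which is homeomorphic to a plane. Its boundary lies in one component of the preimage of $\Gamma$. That component is simply connected, so none of its complementary regions is relatively compact. By the open mapping theorem, the disk covers every such region that it meets. Hence it meets none. The image of the open disk is then an open connected subset of $\Gamma$.
\end{proof}

The corner between $s_i$ and $s_{i+1}$ gives generators
$$x_i\in CF(\gamma_{i+1},\gamma_i),\qquad\bar x_i\in CF(\gamma_i,\gamma_{i+1})$$
in the category of $\overline\Sigma$. With our orientations, $x_1,\dots,x_{k-1}$ are odd, while $x_0$ and $x_k$ are even. Among $\gamma_1,\dots,\gamma_k$ only consecutive curves meet. Hence
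$$E=(\gamma_1\oplus\dots\oplus\gamma_k,\ x_1+\dots+x_{k-1})$$
is a twisted complex. Its subcomplexes on $\gamma_1,\dots,\gamma_i$ define a cone decomposition with linearization $(\gamma_1,\dots,\gamma_k)$.

\begin{prop}\label{p:surface}
Fix spin structures on $\gamma_1,\dots,\gamma_k$.
\begin{itemize}
\item[i.] There is exactly one spin structure on $\gamma_0$ for which $\gamma_0\cong E$. For it, $x_k:\gamma_0\to E$ is an isomorphism.
\item[ii.] Let $Y\in D\fuk^0(\overline\Sigma)$ have even endomorphism ring $\La$. Every cone decomposition of $Y$ with linearization $(\gamma_1,\dots,\gamma_k)$ is isomorphic, after rescaling, to that of $E$. Any two of them agree up to rescaling.
\end{itemize}
\end{prop}

\begin{proof}
Let $A$ be the area of $P$. The curves $\gamma_1,\dots,\gamma_k$ form a basis of $H_1(\widetilde P)$. So near $\widetilde P$ the area form has a primitive whose integral over each of them is zero. By~\eqref{e:homol}, its integral over $\gamma_0$ vanishes too.

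By Lemma~\ref{l:confine}, a nonconstant polygon with boundary on the $\gamma_i$ is a branched cover of $P$ or of $P^*$. By Stokes' theorem, the area of a stable polygon depends only on its corners. If the corners are $x_k,\dots,x_0$, in this cyclic order, then the area is $A$. There is then exactly one nonconstant component, and it maps isomorphically onto $P$ or $P^*$. These embedded convex polygons are regular.

Consider operations whose $r$ inputs are consecutive terms of the cyclic sequence $x_k,\dots,x_0$. They vanish for $r<k$: by parity if $r=1$, and because the first and last curves are disjoint otherwise. For $r=k$ the two polygons give
$$\m_k(x_{i-1},x_{i-2},\dots,x_{i+1})=\kappa_i\bar x_i,\qquad\kappa_i=\pm T^A\pm T^A.$$
For $r=k+1$ we obtain a function
$$\varphi_i=\m_{k+1}(x_{i-1},x_{i-2},\dots,x_{i+1},x_i)$$
on $\gamma_i$. An interior point of $s_i$ lies on the boundary of exactly one of the two polygons, so $\varphi_i$ takes the value $\pm T^A$ there.

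The $A_\infty$-relation for these inputs reads
\begin{equation}\label{e:dphi}
d\varphi_i=\pm\kappa_i\,\m_2(\bar x_i,x_i)\pm\kappa_{i-1}\,\m_2(x_{i-1},\bar x_{i-1}).
\end{equation}
Each $\m_2$ on the right counts one constant triangle, and is a $1$-form of integral $\pm1$. Integrating over $\gamma_i$ gives $\kappa_i=\pm\kappa_{i-1}$.

The boundaries of $P$ and $P^*$ together traverse $\gamma_0$ once. By (F3) we can therefore choose the spin structure on $\gamma_0$ so that $\kappa_0=0$. Then all the $\kappa_i$ vanish, and by~\eqref{e:dphi} each $\varphi_i$ is the constant $\pm T^A$.

It follows that $x_k:\gamma_0\to E$ and $x_0:E\to\gamma_0$ are closed. The composite $\gamma_0\to E\to\gamma_0$ is $\pm\varphi_0$, which is invertible. The component $\gamma_j\to\gamma_i$ of the composite $E\to\gamma_0\to E$ is
$$\pm\m_{k+1+j-i}(x_{j-1},\dots,x_0,x_k,\dots,x_i).$$
This is zero for $j<i$ and equals $\pm T^A$ for $j=i$. The second composite is thus triangular with invertible diagonal. So $x_k$ is an isomorphism.

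The two spin structures on $\gamma_0$ give non-isomorphic objects. Indeed, their Floer cohomology is the cohomology of a circle with coefficients in the nontrivial real line bundle, which is zero. This proves i.

For ii, we show by induction that $Z_i$ is isomorphic, compatibly with the triangles, to the twisted complex on $\gamma_1,\dots,\gamma_i$ with a differential $\sum_{j<i}t_jx_j$, where $t_j\in\La$. The inductive step holds because the complex of morphisms from $\gamma_{i+1}$ to such a twisted complex is spanned by $x_i$.

Suppose some $t_j$ vanished. Then $Y$ would be a sum of two objects with a nonzero morphism $x_j$ between them. Both would be nonzero, contradicting the hypothesis on $Y$. We can therefore rescale the $\gamma_i$ so that all $t_j=1$. The isomorphism $Y\to E$ is unique up to a scalar, and this scalar is absorbed by rescaling all the $\gamma_i$ simultaneously.
\end{proof}

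From now on $\gamma_0$ carries the spin structure given by part i.

\subsection{Closures}

A \emph{cobordism over $P$} is a Lagrangian immersion of a compact manifold $V$ into $P\times M$, transverse to $\partial P\times M$. We require that $\partial V$ be the preimage of $\partial P\times M$, and that it project into $\{p_0,\dots,p_k\}$, where $p_i$ is an interior point of $s_i$. The part of $\partial V$ over $p_i$ is the $i$-th end. The end over $p_0$ is the positive one. A cobordism with cylindrical ends becomes a cobordism over a large polygon by truncation.

\begin{dfn}\label{d:unob}
A \emph{closure} of $V$ consists of a surface $\Sigma\supset\widetilde P$ as above and a sum $\widehat V$ of members of a clean collection in $\Sigma\times M$, whose part over $\widetilde P$ is $V$.

An \emph{unobstructed cobordism} $L_0\cobto(L_1,\dots,L_k)$ is a cobordism together with a closure and a bounding cochain $b$ on $\widehat V$, with potential $\lambda$, such that $(\widehat V,b)$ restricts to the brane $L_i$ over $\gamma_i$ for $0\le i\le k$. The cocycles $u_i$ that exhibit these restrictions, and the choices defining $D$, are part of the data.
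\end{dfn}

The slice of $\widehat V$ over $\gamma_i$ is the $i$-th end of $V$. By Proposition~\ref{p:restrict}, \emph{every} bounding cochain on $\widehat V$ therefore makes $V$ an unobstructed cobordism between suitable branes.

\subsection{The double}\label{ss:double}

Let $V$ be embedded, oriented and relatively spin. Suppose that it is cylindrical outside a closed disk $Q\subset\operatorname{Int}P$. Take a third copy $P'\supset Q'$ of the polygon, carrying a second copy of $V$. Thicken $\widetilde P\sqcup P'$ to a compact oriented surface. For each $i$, attach an oriented band along an arc that prolongs the $i$-th ray of $P$ to the $i$-th ray of $P'$. Cap every boundary circle with a one-holed torus, and extend the area form and the complex structure. This is $\Sigma$.

Over the $i$-th arc place the product of that arc with $L_i$. Together with the two copies of $V$, this gives a closed embedded Lagrangian $\widehat V$ diffeomorphic to the double of $V$. We give it the doubled orientation and relative spin structure.

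Let $\Gamma$ be the union of $Q$, $Q'$ and the $k+1$ prolonged rays. Before capping, the surface retracts onto a graph with three vertices, corresponding to $P^*$, $P$ and $P'$. Each of $\widetilde P$, $\Gamma$ and $\Gamma\cup\gamma_i$ is carried by a homotopy equivalence to a subgraph. Since no cap is a disk, all three are $\pi_1$-injective in $\Sigma$. In particular $\widehat V$ is a closure of $V$.

\begin{lem}\label{l:double}
Every holomorphic disk on $\widehat V$ is a copy of a holomorphic disk on $V$. Every holomorphic strip between $\widehat V$ and $\gamma_i\times L_i$ is a disk in $\{p_i\}\times M$ with boundary on $L_i$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:confine} to $\Gamma$. The projection of a disk to $\Sigma$ is constant or lies in $Q$ or $Q'$, which gives the first assertion. The lemma applied to $\Gamma\cup\gamma_i$ gives the same alternative for a strip. One side of the strip projects to $\gamma_i$, which misses $Q\cup Q'$. So the projection is constant, and equal to $p_i$.
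\end{proof}

\section{Proof of Theorems~\ref{t:A} and~\ref{t:B}}\label{s:proof}

\subsection{The exact triangles}

Let $V:L\cobto(L_1,\dots,L_k)$ be unobstructed, and put $\Phi=\Phi_{(\widehat V,b)}$. Proposition~\ref{p:surface}.i gives a cone decomposition of $\gamma_0$ with linearization $(\gamma_1,\dots,\gamma_k)$. Apply $\Phi$ to it. By Proposition~\ref{p:restrict}, the cocycles $u_i$ identify $\Phi(\gamma_0)$ with $\mathcal Y(L)$ and $\Phi(\gamma_i)$ with $\mathcal Y(L_i)$. The intermediate objects are iterated cones on the $\mathcal Y(L_i)$, so they lie in the essential image of $D\fuk^\lambda(M)$. The resulting cone decomposition is, by definition, $\widetilde{\mathcal F}(V)$. This proves Theorem~\ref{t:A}.i. \qed

\subsection{Compatibility with concatenation}

The hypothesis of Theorem~\ref{t:B} means the following. An arc $c$ joining two corners cuts $P$ into polygons $P'$ and $P''$, with $s_0\subset P''$. The parts $V'$ and $V''$ of $V$ over these polygons are cobordisms. The curve $\gamma_c=c\cup c^*$ is included in $\mathbb G$.

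The subsets $\widetilde P'$ and $\widetilde P''$ of $\widetilde P$ are $\pi_1$-injective. Hence $\widehat V$ is a closure of both $V'$ and $V''$. By Proposition~\ref{p:restrict}, $(\widehat V,b)$ restricts to a brane over $\gamma_c$. Both pieces are thus unobstructed, with this brane as their common end.

Here we give $\gamma_c$ the spin structure that Proposition~\ref{p:surface} prescribes for $P'$. Let $\gamma_0''$ be $\gamma_0$ with the spin structure then prescribed for $P''$. Refine the decomposition of $\gamma_0''$ coming from $P''$ by the decomposition of $\gamma_c$ coming from $P'$. The result has linearization $(\gamma_1,\dots,\gamma_k)$.

By Proposition~\ref{p:surface}.ii we have $\gamma_0''\cong E$, so $\gamma_0''=\gamma_0$ by part i. By part ii again, the refinement agrees up to rescaling with the decomposition coming from $P$. Applying $\Phi$ proves Theorem~\ref{t:B}. \qed

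\subsection{From cone decompositions to cobordisms}

Suppose we are given a cone decomposition $(Z_i)$ with linearization $L_i=(K_i,b_i)$, $1\le i\le k$.

\subsubsection*{Step 1: the Lagrangian}
In a polygon $P$, join $p_0$ to each $p_i$, $i\ge1$, by an embedded arc transverse to $\partial P$. Choose the arcs disjoint away from $p_0$ and pairwise transverse there. Their angles with the positive direction of $\partial P$ at $p_0$ satisfy
\begin{equation}\label{e:angles}
0<\theta_1<\dots<\theta_k<\pi.
\end{equation}
Thicken $\widetilde P$ and prolong the arcs disjointly to the boundary. Join the two ends of each arc by an oriented band, and cap off with one-holed tori. This gives $\Sigma$, together with simple closed curves $\delta_i$ that meet one another only at $p_0$.

The curve $\delta_i$ meets $\gamma_0$ only at $p_0$, meets $\gamma_i$ only at $p_i$, and misses the other $\gamma_j$. In particular it is essential. By~\eqref{e:homol} its two intersections have the same sign. Orient $\delta_i$ so that $p_0\in CF(\gamma_0,\delta_i)$ and $p_i\in CF(\gamma_i,\delta_i)$ are both even.

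Put $X_i=\delta_i\times K_i$ and $\widehat V=X_1\oplus\dots\oplus X_k$. The part $V$ of $\widehat V$ over $P$ is a cobordism, and $\widehat V$ is a closure of it. We include the $\delta_i$ in $\mathbb G$. All the required intersections are clean, being products of clean intersections.

\subsubsection*{Step 2: cochains on the summands}
By Lemma~\ref{l:const}.ii, we may apply Lemma~\ref{l:obstr} to the left $CF(X_i,X_i)$-module $D(X_i;\delta_i,L_i)$. We obtain a bounding cochain $\beta_i$ on $X_i$ with potential $\lambda$, and a cocycle $w_i$ that reduces to $\one_{\delta_i}$. From now on $X_i$ carries $\beta_i$.

The morphisms $p_0$ and $p_i$ are closed, since they span their complexes. Hence $v_i=p_0\cdot w_i$ and $u_i=p_i\cdot w_i$ are cocycles. By Lemma~\ref{l:const}.ii, they show that $X_i$ restricts to $L_i$ over both $\gamma_0$ and $\gamma_i$. In particular $\Psi(X_i)\cong\mathcal Y(L_i)$, where $\Psi=\Psi_{\gamma_0}$.

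\subsubsection*{Step 3: lifting the triangles}
We claim that for $j>i$ the map
\begin{equation}\label{e:ff}
\Psi:HF^*(X_j,X_i)\to H^*\hom_{\widehat{\mathcal F}}(\Psi X_j,\Psi X_i)
\end{equation}
is an isomorphism. By the Yoneda lemma, evaluation on $v_i$ identifies the target with $H^*D(X_j;\gamma_0,L_i)$. The map then becomes $x\mapsto\pm x\cdot v_i$. Its reduction is a quasi-isomorphism by~\eqref{e:angles} and Lemma~\ref{l:const}.iii. The claim follows from Lemma~\ref{l:yoneda}.

We now construct twisted complexes $Y_j$ on $X_1,\dots,X_j$ with $\Psi(Y_j)\cong\mathcal Y(Z_j)$. Start with $Y_1=X_1$. Given $Y_{j-1}$, the five lemma and~\eqref{e:ff} show that $\Psi$ is bijective on morphisms $X_j\to Y_{j-1}[1]$ in cohomology. So the connecting morphism $L_j\to Z_{j-1}[1]$ lifts. Let $Y_j$ be the extension defined by a cocycle representing the lift. Since $\Psi$ is exact, $\Psi(Y_j)\cong\mathcal Y(Z_j)$.

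\subsubsection*{Step 4: the cochain on $\widehat V$}
The differential of $Y_k$ has components $\xi_{ji}\in CF(X_j,X_i)\otimes\La$ with $j>i$. Replacing $\xi_{ji}$ by $T^{C(j-i)}\xi_{ji}$ gives an isomorphic twisted complex. For large $C$, all the components are then defined over $\La_0$ and have zero reduction. The Maurer--Cartan equation for $Y_k$ says that
$$b=\sum_i\beta_i+\sum_{j>i}\xi_{ji}$$
is a bounding cochain on $\widehat V$ with potential $\lambda$. By construction $(\widehat V,b)\cong Y_k$.

For $i\ge1$, only the summand $X_i$ meets $\gamma_i\times M$. Since $\xi$ is strictly triangular, it contributes nothing to the differential of $D((\widehat V,b);\gamma_i,L_i)$. Thus $u_i$ is still a cocycle, and $(\widehat V,b)$ restricts to $L_i$ over $\gamma_i$.

Over $\gamma_0$, Proposition~\ref{p:restrict} shows that $(\widehat V,b)$ restricts to some brane $L$, and that
$$\mathcal Y(L)\cong\Psi(\widehat V,b)\cong\mathcal Y(Z_k).$$
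This proves Theorem~\ref{t:A}.ii. \qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{c:criteria}]
We use the double from \S\ref{ss:double} and write $L_0=L$. Consider the operations on $CF(\widehat V,\widehat V)$ and $CF(L_i,L_i)$, and their actions on $D(\widehat V;\gamma_i,L_i)$. The last complex is the de Rham complex of $L_i$. By Lemma~\ref{l:double}, all the stable curves involved consist of disks on $V$ and spheres in $M$. By (F2), a curve of total Maslov index $\mu$ contributes an operation whose degree is lower by $\mu$ than the classical one.

In case i, every curve of positive area has $\mu\ge2$, because $V$ is oriented. So the geometric curvature $\m_0$ of $\widehat V$ is a function, and the positive area terms of $\m_1$ kill functions. The relation $\m_1(\m_0)=0$ shows that $\m_0$ is a constant $\lambda$. Likewise the curvature of $L_i$ is a constant $\lambda_i$.

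For the same degree reason, the differential $\n_0$ of $D$ kills $\one$. The module relation gives
$$0=\n_0\n_0(\one)=\pm(\lambda-\lambda_i)\one.$$
Hence $\lambda_i=\lambda$, and $(\widehat V,0)$ restricts to $(L_i,0)$ for every $i$.

In case ii all these structures are $\Z$-graded. The folding map retracts $\widehat V$ onto $V$. With excision, this gives
$$H^2(\widehat V,S)\cong H^2(V,S)\oplus H^2(V,\partial V)=0.$$
So the restriction $H^*(\widehat V)\to H^*(S)$ is onto in degree one and injective in degree two. By Lemma~\ref{l:const}.i, the graded form of Lemma~\ref{l:obstr} applies to the left module $\bigoplus_{L_i\subset S}D(\widehat V;\gamma_i,(L_i,b_i))$. It yields a bounding cochain on $\widehat V$ that restricts to the given $b_i$. Proposition~\ref{p:restrict} provides cochains on the other ends.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:K}]
The map is well defined by Theorem~\ref{t:A}.i. It kills the subgroup $N$ generated by the branes isomorphic to zero, which are those with vanishing Floer cohomology. By Theorem~\ref{t:A}.ii, every object is isomorphic to a brane.

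If $B'\cong B$, the zero object has a cone decomposition with linearization $(B',B[1])$. If $A\to B\to C\to A[1]$ is exact, it has one with linearization $(A,C,B[1])$. By Theorem~\ref{t:A}.ii, the elements $B'+B[1]$ and $A+C+B[1]$ lie in $N$. In particular so does $B+B[1]$. Thus $B'=B$ and $B=A+C$ in $G_{cob}^\lambda(M)/N$. Sending an object to any brane isomorphic to it therefore defines an inverse map $K_0\to G_{cob}^\lambda(M)/N$.
\end{proof}

\section{Monotone cobordisms in the projective plane}\label{s:cp2}

We now adopt the conventions of~\cite{BC2}. Coefficients are in $\Z_2$, and there is no grading, so the shift functor is the identity. Lagrangians and cobordisms are embedded and monotone, with minimal Maslov number at least two. The ends are connected and non-narrow, that is, $HF(L,L)\ne0$. The mod $2$ number of Maslov two disks through a point is $d=1$, its value for the Clifford torus. The group $G_{cob}$ is generated by these Lagrangians, and the sum of the ends of a cobordism with no positive end is set equal to zero.

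\subsection{The disk count in the group ring}

Let $Y$ be a connected monotone Lagrangian in $\C P^2$, or a connected monotone cobordism in $\C\times\C P^2$. For a generic almost complex structure and a generic point $q\in Y$, put
$$w_Y=\sum_u[\partial u]\in\Z_2[\pi_1(Y,q)].$$
The sum runs over the Maslov two disks with a boundary marked point at $q$.

\begin{lem}\label{l:central}
If $V$ is a connected monotone cobordism, then $w_V$ is central. It is the image of $w_L$ for every end $L$ of $V$.
\end{lem}

\begin{proof}
Choose a large rectangle $Q\subset\C$, outside of which $V$ is cylindrical. Use an almost complex structure that equals $i\oplus J$ outside $Q\times\C P^2$, with $J$ generic. By the open mapping theorem, a disk on $V$ either projects into $Q$ or lies in a fibre over an end. Disks of the second kind are regular, because the horizontal part of their linearized operator is onto.

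Maslov two disks have minimal area. They are therefore simple~\cite{La} and do not bubble. Choose the structure generically over $Q$. The Maslov two disks with one boundary marked point then form a $3$-manifold without boundary, whose evaluation map to $V$ is proper.

The preimage of a generic path in $V$ is a compact $1$-manifold. Along it the class of $\partial u$, transported back along the path, is locally constant. So transport along any path takes the count at one endpoint to the count at the other. Closed paths give the first assertion. Paths that run far into an end give the second.
\end{proof}

\subsection{Rigidity}

Call a torus $L$ \emph{triangular} if the convex hull of the support of $w_L$ in $\pi_1(L)\otimes\R$ is a triangle with $0$ in its interior. The Clifford torus is triangular, since $w_\T=x+y+x^{-1}y^{-1}$ by~\cite{Cho}.

\begin{prop}\label{p:rigid}
Let $V\subset\C\times\C P^2$ be a connected monotone cobordism with a non-narrow triangular end $L$. Then $V$ is diffeomorphic to $L\times[0,1]$, and its other end is triangular.
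\end{prop}

\begin{proof}
We regard $V$ as a compact $3$-manifold. Its Maslov homomorphism takes the value $2$ but not the value $1$, so all its values are even. Every loop in $V$ bounds a disk in $\C\times\C P^2$, so $V$ is orientable.

Every end is then an orientable Lagrangian surface in $\C P^2$. Such a surface is null-homologous, so its Euler characteristic vanishes and it is a torus. Moreover, $V$ has an end other than $L$. Otherwise $HF(L,L)$ would vanish, by~\cite[Theorem 2.2.1]{BC1}.

Suppose that $\pi_1(L)\to\pi_1(V)$ is not injective. By the loop theorem, $V=(S^1\times D^2)\#V'$, where $L$ is the boundary of the solid torus. Thus $\pi_1(V)=\langle t\rangle*\pi_1(V')$, and $\pi_1(L)$ maps onto the infinite cyclic group $\langle t\rangle$.

A nonzero linear function on a triangle attains its maximum or its minimum at a single vertex. As $0$ is interior to the triangle, the value there is nonzero. Hence the image $w_V\in\Z_2[t^{\pm1}]$ of $w_L$ contains a term $t^j$ with $j\ne0$. The manifold $V'$ has a torus in its boundary, so there is an element $g\ne1$ in $\pi_1(V')$. But $gt^jg^{-1}\notin\langle t\rangle$, which contradicts the centrality of $w_V$.

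So $\pi_1(L)$ is a subgroup of $\pi_1(V)$. The support of $w_V$ generates a subgroup $H$ of finite index in $\pi_1(L)$. By Lemma~\ref{l:central}, $H$ is normal in $\pi_1(V)$. Let $\widetilde V$ be the corresponding regular cover, so that $H_1(\widetilde V;\Q)=\Q^2$. The preimage of $L$ consists of $[\pi_1(V):\pi_1(L)]$ tori.

Take any $r$ boundary tori of the oriented $3$-manifold $\widetilde V$. The kernel of the map from their first homology to $H_1(\widetilde V;\Q)$ is isotropic for the intersection form. Hence $2r-2\le r$, that is, $r\le2$.

It follows that the index of $\pi_1(L)$ is finite. So $\widetilde V$ is compact, and its boundary consists of at most two tori. At least one of them lies over an end other than $L$. Therefore $\pi_1(L)=\pi_1(V)$. By~\cite[Chapter 10]{He} and the Poincar\'e conjecture, $V\cong L\times[0,1]$. Lemma~\ref{l:central} now identifies the disk counts of the two ends.
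\end{proof}

\subsection{Proof of Theorem~\ref{t:C}}

By~\cite{BC4}, the ring $HF(\T,\T)$ is four-dimensional, with generators $a,b$ satisfying
$$a^2=b^2=ab+ba=1.$$
In particular $\T$ is non-narrow, and the first assertion is a case of Proposition~\ref{p:rigid}.

Put $\nu(L)=1\in\Z_2$ if $L$ is a triangular torus, and $\nu(L)=0$ otherwise. By Proposition~\ref{p:rigid}, each component of a cobordism has either no triangular end or exactly two. So $\nu$ descends to $G_{cob}(\C P^2)$. Since $\nu(\T)=1$, the class of $\T$ in this group is nonzero.

Now put $n=1+a$ and $h=1+b$. Then $n^2=0$ and $nh+hn=1$. Thus
$$\T\xrightarrow{\ n\ }\T\xrightarrow{\ n\ }\T\xrightarrow{\ n\ }\T$$
is a candidate triangle whose identity is null-homotopic. Every such triangle is exact~\cite[Proposition 1.3.8]{Ne}. Hence $[\T]=2[\T]$ in $K_0$, so $[\T]=0$.

This triangle is a cone decomposition of $\T$ with linearization $(\T,\T)$. No cobordism induces it, because a cobordism has an even number of triangular ends. So the functor of~\cite{BC2} is not full. \qed

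\appendix
\section{Two lemmas on filtered $A_\infty$-modules}

\subsection{Existence of bounding cochains}

The following is a homotopy version of Fukaya's lemma on cyclic elements~\cite[\S6]{Fu}. A bar denotes reduction, and a superscript $b$ denotes insertion of $b$ in all possible ways.

\begin{lem}\label{l:obstr}
Let $(D,\n)$ be a gapped left or right module over a gapped curved $A_\infty$-algebra $(A,\m)$. Let $\bar u\in\bar D$ be an even cocycle, and let $f:\bar A\to\bar D$ be given by the action on $\bar u$. If $f$ is a quasi-isomorphism, there are an odd $b\in A$ with zero reduction and an even $u\in D$ reducing to $\bar u$, such that
$$\m_0^b=0,\qquad\n_0^b(u)=0.$$
If everything is $\Z$-graded and $\deg\bar u=0$, it suffices that $f$ be onto on $H^1$ and injective on $H^2$.
\end{lem}

\begin{proof}
We use induction along a discrete monoid containing all the exponents, starting from $b=0$ and $u=\bar u$. Suppose that, up to terms of higher order,
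$$\m_0^b=T^Eo,\qquad\n_0^b(u)=T^Eo',\qquad E>0.$$
The coefficients of $T^E$ in the algebra and module relations give $do=0$ and $do'=\pm f(o)$.

Since $f$ is injective on cohomology, $o$ is exact. Adding a term $T^Ea$ to $b$, we can arrange that $o=0$. Then $o'$ is closed. Since $f$ is onto on cohomology, $o'=f(a')+dv$ with $a'$ closed. Adding $\pm T^Ea'$ to $b$ and $\pm T^Ev$ to $u$ removes $o'$ and keeps $o=0$.

The process converges by completeness. In the graded case, $o$ has degree two and $o'$ has degree one.
\end{proof}

\subsection{Representability}

\begin{lem}\label{l:yoneda}
A gapped chain map whose reduction is a quasi-isomorphism is itself a quasi-isomorphism.

Let $D$ be a gapped right module over the category of branes, and let $u\in D(L)$ be an even cocycle. Suppose that $y\mapsto u\cdot y$ reduces to a quasi-isomorphism $CF(L,N)\to D(N)$ for every $N$. Then $u$ induces a quasi-isomorphism of modules $\mathcal Y(L)\to D$.
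\end{lem}

\begin{proof}
The cone of the chain map has acyclic reduction. The leading term of a cocycle in the cone can therefore be removed by subtracting a coboundary. Iterating along a discrete monoid shows that the cocycle is exact.

The maps $(y_0,\dots,y_r)\mapsto\pm\n_{r+1}(u;y_0,\dots,y_r)$ form the Yoneda homomorphism associated with $u$. By the first assertion it is a quasi-isomorphism. Over the field $\La$ it is then invertible up to homotopy.
\end{proof}

\end{document}
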